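\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\vol}{\operatorname{vol}}
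\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Non-Gaussian windows with maximal frame set]{Non-Gaussian windows that generate Gabor frames\\ over every lattice of density greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the theorem of Lyubarskii, Seip, and Wallst\'en, a Gaussian generates a Gabor frame over every lattice in $\R^2$ of covolume less than one. We show that this property does not characterize Gaussians. It holds for $(t-c)\e^{-\pi t^2}$ for every complex $c\neq0$, although it fails at infinitely many densities for the first Hermite function, which is the case $c=0$. It also holds for $Q(t)\e^{-\pi t^2}$ whenever the entire function $Q$ varies slowly along one half of each line through the origin. This gives open sets of polynomial--Gaussian examples in every degree, and infinite-dimensional families of Gaussian mixtures. In the opposite direction, if $Q$ is a real polynomial whose extreme real zeros are simple and have opposite signs, then the frame property fails on a lattice of covolume $(q-1)/q$ for every large $q$.
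\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

We write $T_xg(t)=g(t-x)$ and $M_\omega g(t)=\e^{2\pi\ii\omega t}g(t)$ for translation and modulation on $L^2(\R)$. A lattice is a set $\Lambda=S\Z^2$ with $S\in GL_2(\R)$. Its covolume is $\vol(\Lambda)=|\det S|$, and its density is $1/\vol(\Lambda)$. The Gabor system
\[
  \cG(g,\Lambda)=\{M_\omega T_xg:(x,\omega)\in\Lambda\}
\]
is a frame if, for some $0<A\le B<\infty$,
\[
  A\|f\|_{L^2}^2\le\sum_{(x,\omega)\in\Lambda}|\langle f,M_\omega T_xg\rangle|^2\le B\|f\|_{L^2}^2
  \quad\text{for all }f\in L^2(\R).
\]
Following \cite{Gro14}, the full frame set of the window $g$ is
\[
  \cF_{\mathrm{full}}(g)=\{\Lambda\subset\R^2\text{ a lattice}:\cG(g,\Lambda)\text{ is a frame}\}.
\]
For $g$ in the Feichtinger algebra $M^1(\R)$, which contains the Schwartz class, the upper frame bound always exists. The density theorem and the Balian--Low theorem then show that every $\Lambda\in\cF_{\mathrm{full}}(g)$ has $\vol(\Lambda)<1$; see \cite{FK,Gro14}. We call $g\in M^1(\R)$ \emph{universal} if there is no other restriction, that is, if
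\[
  \cF_{\mathrm{full}}(g)=\{\Lambda:\vol(\Lambda)<1\}.
\]

Lyubarskii \cite{Lyu} and Seip and Wallst\'en \cite{Seip,SW} proved that $\varphi(t)=\e^{-\pi t^2}$ is universal. By metaplectic invariance, so is every generalized Gaussian $\e^{-\alpha t^2+\beta t+\gamma}$ with $\re\alpha>0$. Many other windows have since been shown to give frames over all \emph{rectangular} lattices of covolume less than one. However, we know of no other universal window in the literature. This leads to the following question.

\begin{question}\label{q:main}
Is every universal window a generalized Gaussian?
\end{question}

The answer is no, and the first examples are very simple.

\begin{theorem}\label{thm:linear}
For $c\in\C$, let $g_c(t)=(t-c)\e^{-\pi t^2}$.
\begin{enumerate}[(i)]
\item If $c\neq0$, then $\cG(g_c,\Lambda)$ is a frame if and only if $\vol(\Lambda)<1$.
\item The system $\cG(g_0,\Lambda)$ is a frame if and only if $\vol(\Lambda)<1$ and $\vol(\Lambda)\neq(q-1)/q$ for all integers $q\geq2$.
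\end{enumerate}
\end{theorem}

The window $g_0$ is a multiple of the first Hermite function $h_1$. For rectangular lattices, part (ii) is the conjecture of Lyubarskii and Nes \cite{LN}, proved by Faulhuber and Petersen \cite{FP}. Part (i) says that adding any nonzero multiple of the Gaussian to $h_1$ removes all of its obstructions, on all lattices, and creates no new ones.

Our main theorem shows that universal windows are far more plentiful.

\begin{definition}
Let $Q\not\equiv0$ be entire and let $\eps>0$. We say that $Q$ is \emph{$\eps$-flat} at $z\in\C$ if
\[
  |Q(z+w)|\le2\,|Q(z)|\,\e^{\eps|w|}\quad\text{for all }w\in\C.
\]
\end{definition}

\begin{theorem}\label{thm:main}
There is an absolute constant $\eps>0$ with the following property. Let $Q\not\equiv0$ be entire. Assume that, for every $\theta\in\R$, the function $Q$ is $\eps$-flat at all points of at least one of the two rays $\e^{\ii\theta}[0,\infty)$ and $\e^{\ii\theta}(-\infty,0]$. Then $Q(t)\e^{-\pi t^2}$ is universal.
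\end{theorem}

\begin{corollary}\label{cor:examples}
With $\eps$ as in Theorem~\ref{thm:main}, the following windows are universal.
\begin{enumerate}[(i)]
\item $Q(t)\e^{-\pi t^2}$, where $Q$ is a polynomial of degree $n$ with zeros $w_1,\ldots,w_n$, and every segment $[w_j,w_k]$, $1\le j\le k\le n$, has distance at least $n/\eps$ from the origin.
\item $Q(t-c)\e^{-\pi t^2}$, for every nonzero polynomial $Q$ and all $c\in\C$ of sufficiently large modulus.
\item $Q(t)\e^{-\gamma t^2}$, for all sufficiently large $\gamma>0$, whenever $Q$ is a polynomial with $Q(0)\neq0$ and no two of its zeros lie on opposite rays from the origin.
\item $\bigl(1+\int_{[0,\eps]}\e^{\zeta st}\,d\mu(s)\bigr)\e^{-\pi t^2}$, where $|\zeta|=1$ and $\mu$ is any complex measure of total variation at most $1/3$.
\end{enumerate}
\end{corollary}

Almost every complex polynomial of a given degree satisfies the hypothesis of (iii). The family in (iv) is infinite-dimensional. For $\zeta=1$ and $\mu\geq0$, it consists of positive mixtures of translated Gaussians.

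The condition on opposite rays reflects a real obstruction.

\begin{theorem}\label{thm:converse}
Let $Q$ be a real polynomial whose smallest real zero is negative and whose largest real zero is positive. Assume that both have odd multiplicity. Then, for every sufficiently large integer $q$, there are $a,b>0$ with $ab=(q-1)/q$ such that $\cG(Q\varphi,a\Z\times b\Z)$ is not a frame.
\end{theorem}

Together, these results give a dichotomy. Let $Q$ have degree $n$ and $n$ simple real zeros, all of modulus at least $n/\eps$. Then $Q\varphi$ is universal if and only if all the zeros have the same sign. Theorem~\ref{thm:converse} also applies to every Hermite function $h_n$ with $n\geq2$. In particular, those of even order have obstructions on all but finitely many of the hyperbolas $ab=(q-1)/q$. We do not classify all universal windows, and we do not optimize $\eps$.

\begin{remark}
Some cases of Theorem~\ref{thm:linear} were known. Liehr, Shafkulovska, and Taylor \cite{LST} treat all lattices of rational covolume $p/q$ with $q\geq p+2$. Lemvig \cite{Lem26}, extending \cite{FP}, treats all rectangular lattices whose covolume is not of the form $(q-1)/q$. These criteria depend only on the degree of the polynomial, so they cannot distinguish $g_c$ from $h_1$. Universality is decided at the covolumes $(q-1)/q$, which they leave open.
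\end{remark}

We outline the proofs. In \S~\ref{sec:prelim}, we pass to the Bargmann--Fock space. In \S~\ref{sec:wronskian}, we use the Wronskian amplification of \cite{FP} as a bound on the dimension of a solution space. The bound is unaffected by factors $\e^{wz}$, and such factors shift the polynomial in the window. All the shifted windows therefore share one finite-dimensional space of obstructions. In degree one, this space has room for only one value of $c$, and symmetry forces that value to be $0$.

Theorem~\ref{thm:main} does not follow from the usual perturbation arguments. The condition number of the Gaussian frame blows up both when $\vol(\Lambda)\to1$ and when the lattice degenerates. We treat these two difficulties by different methods. In \S~\ref{sec:round}, we consider lattices without short vectors. We arrange the lattice translates of a Fock function into a holomorphic curve in $\ell^2(\Lambda)$, whose Riesz mass per cell is $\vol(\Lambda)$. A local estimate shows that a failure of the frame inequality needs mass at least one. In \S~\ref{sec:thin}, we consider lattices with a short vector. We select a square submatrix of the Ron--Shen matrix whose diagonal lies on the side where $Q$ is flat, and we make it diagonally dominant with an explicit weight. Finally, \S~\ref{sec:converse} proves Theorem~\ref{thm:converse} by a topological argument.

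\subsection{Related work}

The rectangular frame set is known to be maximal for the hyperbolic secant \cite{JS}, for totally positive functions \cite{GS,GRS,DGLST}, and for certain rational functions \cite{BKL}. These theorems do not address rotated lattices. Rotating a lattice amounts to applying a fractional Fourier transform to the window, and this does not preserve the classes just listed.

For a polynomial of degree $n$ times a Gaussian, Gr\"ochenig and Lyubarskii \cite{GL} proved the frame property when $\vol(\Lambda)<1/(n+1)$. Ulanovskii and Zlotnikov \cite{UZ} showed that this threshold is sharp for the class as a whole. Lemvig \cite{Lem26} proved that rectangular obstructions occur only at $ab=p/q$ with $q-p\le n$. Proposition~\ref{prop:count} below contains this result, and its Wronskian and Jensen estimates follow \cite{FP,Lem26}. The obstruction for odd windows is due to Lyubarskii and Nes \cite{LN}, and Faulhuber \cite{Fau} extended it to arbitrary lattices. Further obstructions for Hermite functions, lying on finitely many hyperbolas, were found in \cite{Lem17,HLV}.

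The lower frame bound obtained in \S~\ref{sec:round} is of order $1-\vol(\Lambda)$. For the Gaussian on square lattices, this is the exact order found by Borichev, Gr\"ochenig, and Lyubarskii \cite{BGL}. Selecting an invertible submatrix of the Ron--Shen matrix \cite{RS} is a familiar device; see, for example, \cite{GS}. Our selection in \S~\ref{sec:thin} is dominant only on average, in the spirit of the Avdonin-type condition of Baranov, Belov, and Gr\"ochenig \cite{BBG}.

\section{Preliminaries and reduction to the Fock space}\label{sec:prelim}

Let $\cA^2$ and $\cA^\infty$ be the spaces of entire functions $F$ for which $F(z)\e^{-\pi|z|^2/2}$ belongs to $L^2(\C)$ and to $L^\infty(\C)$, respectively. The Bargmann transform
\begin{equation}\label{eq:bargmann}
  Bf(z)=2^{1/4}\e^{-\pi z^2/2}\int_\R f(t)\,\e^{2\pi tz-\pi t^2}\,dt
\end{equation}
is unitary from $L^2(\R)$ onto $\cA^2$. It maps the modulation space $M^\infty(\R)$ bijectively onto $\cA^\infty$. We refer to \cite{GroBook} for background. For $\lambda\in\C$, put
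\[
  W_\lambda F(z)=\e^{-\pi\bar\lambda z-\pi|\lambda|^2/2}F(z+\lambda).
\]
A direct computation gives
\begin{gather}
  |W_\lambda F(z)|\,\e^{-\pi|z|^2/2}=|F(z+\lambda)|\,\e^{-\pi|z+\lambda|^2/2},\label{eq:covariance}\\
  W_\lambda W_\mu=\e^{\pi\ii\im(\bar\lambda\mu)}W_{\lambda+\mu}=\e^{2\pi\ii\im(\bar\lambda\mu)}W_\mu W_\lambda.\label{eq:commutation}
\end{gather}
We identify $(x,\omega)\in\R^2$ with $\lambda=x-\ii\omega$. Then $B(M_\omega T_x)^*$ equals $W_\lambda B$ up to a constant of modulus one.

Let $Q$ be an entire function of exponential type. Then $Q\varphi$ is a Schwartz function. Define
\begin{equation}\label{eq:functional}
  \ell_Q(F)=\sum_{k\geq0}\frac{\overline{Q^{(k)}(0)}}{k!\,(2\pi)^k}\,\frac{d^k}{dz^k}\Bigl(\e^{\pi z^2/2}F(z)\Bigr)\Big|_{z=0}.
\end{equation}
Differentiating the integral in \eqref{eq:bargmann} and summing the Taylor series of $Q$ by dominated convergence, we find $\ell_Q(Bf)=2^{1/4}\langle f,Q\varphi\rangle$. Hence
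\begin{equation}\label{eq:coefficients}
  |\langle f,M_\omega T_x(Q\varphi)\rangle|=2^{-1/4}\,|\ell_Q(W_\lambda Bf)|.
\end{equation}
This holds for $f\in L^2(\R)$ and, when $Q$ is a polynomial, also for $f\in M^\infty(\R)$.

We use the following characterization of lattice Gabor frames.

\begin{theorem}[\cite{Gro07}]\label{thm:injective}
Let $g\in M^1(\R)$ and let $\Lambda\subset\R^2$ be a lattice. Then $\cG(g,\Lambda)$ is a frame if and only if $f=0$ is the only $f\in M^\infty(\R)$ with $\langle f,M_\omega T_xg\rangle=0$ for all $(x,\omega)\in\Lambda$.
\end{theorem}

The next lemma is a form of Mehler's formula. Throughout, $Z$ is a real random variable with density $\sqrt2\,\e^{-2\pi t^2}$.

\begin{lemma}\label{lem:rotation}
Let $Q$ be of exponential type, let $\theta\in\R$, and choose $\kappa\in\C$ with $\kappa^2=1-\e^{2\ii\theta}$. Set
\[
  Q_\theta(y)=\E\,Q(\e^{\ii\theta}y+\kappa Z).
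\]
Then $\cG(Q\varphi,\Lambda)$ is a frame if and only if $\cG(Q_\theta\varphi,\e^{-\ii\theta}\Lambda)$ is a frame.
\end{lemma}

\begin{proof}
Completing the square in \eqref{eq:bargmann} gives $B(Q\varphi)(z)=2^{-1/4}\,\E\,Q(z/2+Z)$. The same formula applies to $Q_\theta$, which is again of exponential type. Let $Z'$ be an independent copy of $Z$. Since $\e^{2\ii\theta}+\kappa^2=1$, we have $\E(\e^{\ii\theta}Z'+\kappa Z)^k=\E Z^k$ for all $k\geq0$. Expanding $Q$ around $\e^{\ii\theta}z/2$, we obtain
\[
  B(Q_\theta\varphi)(z)=B(Q\varphi)(\e^{\ii\theta}z).
\]
The map $F\mapsto F(\e^{\ii\theta}\,\cdot)$ is unitary on $\cA^2$ and conjugates $W_\lambda$ to $W_{\e^{-\ii\theta}\lambda}$. The two Gabor systems are therefore unitarily equivalent, up to phase factors.
\end{proof}

If $Q$ is $\eps$-flat at some point $z$, then $Q(z)\neq0$ and $Q$ is of exponential type. Cauchy's estimate on the circle of radius $k/\eps$, together with $k!\le k^k$, gives
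\begin{equation}\label{eq:flat-derivatives}
  |Q^{(k)}(z)|\le2(\e\eps)^k|Q(z)|\quad\text{for all }k\geq1.
\end{equation}
Flatness enters the proof of Theorem~\ref{thm:main} only through the two estimates below.

\begin{lemma}\label{lem:flat}
Let $0<\eps\le1$.
\begin{enumerate}[(i)]
\item Let $Q$ be $\eps$-flat at $0$ with $Q(0)=1$, and let $\eps\le s\le1$. For every entire function $H$ with values in a Hilbert space, the series defining $\ell_Q(H)$ converges in norm, and
\[
  \|\ell_Q(H)-H(0)\|\le\frac{10\,\eps}{s}\,\max_{|z|\le s}\|H(z)\|.
\]
\item Let $Q$ be $\eps$-flat on $\e^{\ii\theta}(-\infty,0]$, and assume that
\begin{equation}\label{eq:eps-one}
  \E\exp\bigl(\e\eps(1+\sqrt2\,|Z|)\bigr)\le\tfrac54.
\end{equation}
Then, for all real $y\le1$ and $v\in\R$,
\begin{equation}\label{eq:one-sided}
  Q_\theta(y)\neq0\quad\text{and}\quad|Q_\theta(y+v)|\le5\,\e^{|v|}\,|Q_\theta(y)|.
\end{equation}
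\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i). On the unit disc, $|\e^{\pi z^2/2}|\le5$. By \eqref{eq:flat-derivatives} and Cauchy's estimate, the term of index $k\geq1$ in \eqref{eq:functional} has norm at most $10\,(\e\eps/2\pi s)^k\max_{|z|\le s}\|H(z)\|$. Since $\e\eps/2\pi s\le\eps/2s\le1/2$, summation gives the claim.

We prove (ii). The function $Q$ is $\eps$-flat at $z=\e^{\ii\theta}(y-1)$, and
\[
  Q_\theta(y+v)=\E\,Q\bigl(z+\e^{\ii\theta}(1+v)+\kappa Z\bigr),\qquad|\kappa|\le\sqrt2.
\]
Flatness and \eqref{eq:eps-one} give $|Q_\theta(y+v)|\le\frac52\,\e^{|v|}|Q(z)|$. By \eqref{eq:flat-derivatives}, we also have
\[
  |Q(z+w)-Q(z)|\le2\,(\e^{\e\eps|w|}-1)\,|Q(z)|.
\]
Taking $v=0$ and using \eqref{eq:eps-one} again, we get $|Q_\theta(y)|\geq\frac12|Q(z)|$. This proves \eqref{eq:one-sided}.
\end{proof}

\section{Wronskians with exponential weights}\label{sec:wronskian}

In this section, we fix the lattice and vary the window. The following count is the key to Theorem~\ref{thm:linear}.

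\begin{proposition}\label{prop:count}
Let $Q$ be a nonzero polynomial of degree $n$, and let $\Lambda$ be a lattice of covolume $\delta<1$. Let
\[
  X=\{c\in\C:\cG(Q(\cdot-c)\varphi,\Lambda)\text{ is not a frame}\}.
\]
If $\delta$ is irrational, then $X$ is empty. If $\delta=p/q$ in lowest terms, then $\#X\le n/(q-p)$.
\end{proposition}

To prove it, let $\cK$ be the vector space of all entire functions $H$ such that
\[
  \ell_Q(W_\lambda H)=0\quad\text{for all }\lambda\in\Lambda
  \qquad\text{and}\qquad
  |H(z)|\le C\e^{\pi|z|^2/2+C|z|}\quad\text{for some }C=C(H).
\]
By \eqref{eq:covariance} and \eqref{eq:commutation}, the space $\cK$ is invariant under $W_\lambda$ for every $\lambda\in\Lambda$.

\begin{lemma}\label{lem:dimension}
We have $\dim\cK\le n/(1-\delta)$.
\end{lemma}

\begin{proof}
Let $V\subset\cK$ be a subspace of finite dimension $N>n$, and let
\[
  \cW=\det\bigl(H_j^{(k)}\bigr)_{0\le j,k<N}
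\]
be the Wronskian of a basis of $V$. It is not identically zero, because the $H_j$ are analytic and linearly independent. A change of basis multiplies it by a nonzero constant.

Fix $\lambda\in\Lambda$. Choose the basis so that the orders of vanishing $o_j$ of $H_j$ at $\lambda$ satisfy $o_0<\cdots<o_{N-1}$. The functional $\ell_Q$ is a combination of derivatives at $0$ of order at most $n$, and the $n$-th derivative has a nonzero coefficient. Hence no element of $\cK$ vanishes to order exactly $n$ at $\lambda$. It follows that $o_j\geq j+1$ for $j\geq n$. Every term in the expansion of the determinant thus vanishes at $\lambda$ to order at least $\sum_j(o_j-j)\geq N-n$.

Consequently, $\cW$ has at least $(N-n)\pi r^2/\delta-O(r)$ zeros in the disc $|z|\le r$. Cauchy's estimate on discs of radius one gives $\log|\cW(z)|\le N\pi|z|^2/2+O(1+|z|)$. Jensen's formula now yields
\[
  \frac{(N-n)\pi R^2}{2\delta}\le\frac{N\pi R^2}{2}+O(R)\quad\text{as }R\to\infty.
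\]
Hence $N(1-\delta)\le n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
For $c\in\C$, put $w=2\pi\bar c$. From \eqref{eq:functional} and the definition of $W_\lambda$,
\begin{equation}\label{eq:twist}
  \ell_{Q(\cdot-c)}(F)=\ell_Q(\e^{-wz}F),
  \qquad
  W_\lambda(\e^{-wz}F)=\e^{-w\lambda}\,\e^{-wz}\,W_\lambda F.
\end{equation}
By Theorem~\ref{thm:injective}, \eqref{eq:coefficients}, and \eqref{eq:twist}, we have $c\in X$ if and only if
\[
  \cK_c:=\cK\cap\e^{-wz}\cA^\infty\neq\{0\}.
\]
Each $\cK_c$ is finite-dimensional and invariant under the invertible operators $W_\lambda$, $\lambda\in\Lambda$. Apply \eqref{eq:commutation} to a basis $\lambda,\mu$ of $\Lambda$ and take determinants on $\cK_c$. Since $\im(\bar\lambda\mu)=\pm\delta$, we obtain
\[
  \delta\dim\cK_c\in\Z.
\]
If $\delta$ is irrational, this shows that $X$ is empty. If $\delta=p/q$, it shows that $\dim\cK_c\geq q$ for every $c\in X$.

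The operator $W_\lambda$ is an isometry of $\cA^\infty$. By \eqref{eq:twist}, all of its eigenvalues on $\cK_c$ therefore have modulus $\e^{-2\pi\re(\bar c\lambda)}$. Let $c_1,\ldots,c_m\in X$ be distinct. A lattice is not contained in finitely many lines, so there is $\lambda\in\Lambda$ for which the numbers $\re(\bar c_j\lambda)$ are distinct. The spectra of $W_\lambda$ on $\cK_{c_1},\ldots,\cK_{c_m}$ are then disjoint, and the sum of these subspaces is direct. Lemma~\ref{lem:dimension} gives
\[
  mq\le\dim\cK\le\frac{nq}{q-p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The condition $\vol(\Lambda)<1$ is necessary, as recalled in \S~\ref{sec:intro}. Assume that it holds, and apply Proposition~\ref{prop:count} with $Q(t)=t$. The set $X$ has at most one element, and it is empty unless $\vol(\Lambda)=(q-1)/q$ for some $q\geq2$.

We have $g_c(-t)=-g_{-c}(t)$ and $-\Lambda=\Lambda$. Reflection in $t$ therefore shows that $X=-X$. Hence $X\subset\{0\}$. This proves (i) and the sufficiency in (ii).

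Finally, an odd window in $M^1(\R)$ never generates a frame over a lattice of covolume $(q-1)/q$ \cite{LN,Fau}. This gives the necessity in (ii).
\end{proof}

\section{Lattices without short vectors}\label{sec:round}

We begin the proof of Theorem~\ref{thm:main}. Throughout this section, $\Lambda$ has covolume $\delta<1$, and its shortest nonzero vector has length $b>1/4$. Every closed disc of radius $1/8$ then injects into $\C/\Lambda$. Since $\pi b^2/4\le\delta$, we have $b<2$. The lattice lines parallel to a shortest vector are at distance $\delta/b<4$ from each other. Hence every point of $\C$ lies within distance $3$ of $\Lambda$.

Let $F\in\cA^2$ be nonzero, and define
\[
  \Phi(z)=\bigl(W_\lambda F(z)\bigr)_{\lambda\in\Lambda},
  \qquad
  \rho(z)=\|\Phi(z)\|_{\ell^2}^2\,\e^{-\pi|z|^2}=\sum_{\lambda\in\Lambda}|F(z+\lambda)|^2\e^{-\pi|z+\lambda|^2}.
\]
The function $\rho$ is $\Lambda$-periodic, and its integral over a fundamental domain is $\|F\|_{\cA^2}^2$. By the sub-mean value property, $\Phi$ is locally bounded in $\ell^2(\Lambda)$. It is thus an entire function with values in $\ell^2(\Lambda)$. We normalize $F$ so that
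\begin{equation}\label{eq:normalization}
  \max_{z\in\C}\rho(z)=1,\quad\text{and therefore}\quad\|F\|_{\cA^2}^2\le\delta<1.
\end{equation}
For $t>0$, let $m(t)$ be the mean value of $\log\|\Phi\|$ over the circle $|z|=t$.

\begin{lemma}\label{lem:means}
There is an absolute constant $r\in(0,1/8]$ such that
\[
  m(r)\geq\log(100\,r^2)
  \quad\text{and}\quad
  m(r)-m(r/2)\le\delta\log2.
\]
\end{lemma}

\begin{proof}
The function $\log\|\Phi\|=\frac\pi2|z|^2+\frac12\log\rho$ is subharmonic. Its Riesz measure $\nu=\frac1{2\pi}\Delta\log\|\Phi\|$ is $\Lambda$-periodic. Since $\Delta\log\rho$ has total mass zero on $\C/\Lambda$, the measure $\nu$ has total mass $\delta$ there. Each closed disc of radius $1/8$ thus has $\nu$-measure at most $\delta$. Jensen's formula gives
\begin{equation}\label{eq:jensen}
  m(t_2)-m(t_1)\le\delta\log(t_2/t_1)\quad\text{for }0<t_1<t_2\le1/8.
\end{equation}
Covering the disc $|z|\le6$ by discs of radius $1/8$, we see in the same way that $m(6)-m(1/8)$ is bounded by an absolute constant.

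On the disc $|z|\le6$, the function $18\pi-\log\|\Phi\|$ is nonnegative and superharmonic. There is a point $z_*$ with $|z_*|\le3$ and $\rho(z_*)=1$, and at this point the function is at most $18\pi$. The Poisson kernel of the disc at $z_*$ is at least $1/3$. Hence $18\pi-m(6)\le54\pi$.

It follows that $m(1/8)\geq-C$ for an absolute constant $C$. By \eqref{eq:jensen}, we have $m(r)\geq\log(8r)-C$ for $0<r\le1/8$. We take $r=\min\{1/8,\,8\e^{-C}/100\}$.
\end{proof}

We fix this $r$, put $s=r/2$, and assume from now on that
\begin{equation}\label{eq:eps-two}
  \eps\le s^3/100.
\end{equation}

The idea of the next proof is as follows. If $\Phi(0)$ is small, then the component of $\Phi$ in the direction $\Phi'(0)$ has a simple zero near $0$. On its own, this component would carry Riesz mass one. Only mass $\delta$ is available, so the orthogonal part of $\Phi$ must be dominated by its constant term. The functional $\ell_Q$ detects this term.

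\begin{proposition}\label{prop:round}
Let $Q$ be $\eps$-flat at $0$ with $Q(0)=1$. Then $\cG(Q\varphi,\Lambda)$ is a frame with lower bound $s^4(1-\delta)/6$.
\end{proposition}

\begin{proof}
Let $f\in L^2(\R)$ be nonzero, and normalize $F=Bf$ as in \eqref{eq:normalization}. By \eqref{eq:coefficients}, the sum in the frame inequality equals $2^{-1/2}\|\ell_Q(\Phi)\|^2$. Since $\|f\|_{L^2}\le1$, it suffices to prove
\begin{equation}\label{eq:round-goal}
  \|\ell_Q(\Phi)\|\geq\tfrac12s^2\sqrt{1-\delta}.
\end{equation}
By Lemma~\ref{lem:flat}(i) and \eqref{eq:eps-two}, every entire $H\colon\C\to\ell^2(\Lambda)$ satisfies
\begin{equation}\label{eq:near-evaluation}
  \|\ell_Q(H)-H(0)\|\le\frac{s^2}{10}\max_{|z|\le s}\|H(z)\|.
\end{equation}
Write $\Phi(z)=\sum_k\Phi_kz^k$. On the unit disc, $\|\Phi\|\le\e^{\pi/2}<5$, and so $\|\Phi_k\|\le5$ for all $k$. If $\|\Phi_0\|\geq s^2$, then \eqref{eq:round-goal} follows at once from \eqref{eq:near-evaluation}. We therefore assume that $\|\Phi_0\|<s^2$.

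On the annulus $s\le|z|\le r$, we then have $\|\Phi(z)-z\Phi_1\|\le11|z|^2$. Put $\beta=\|\Phi_1\|$. The first inequality of Lemma~\ref{lem:means} gives $\beta r+11r^2\geq100r^2$, that is, $\beta\geq89r$. Decompose
\[
  \Phi(z)=\phi(z)\,\frac{\Phi_1}{\beta}+G(z),
\]
where $\phi$ is scalar and $G(z)$ is orthogonal to $\Phi_1$. The Taylor coefficients $G_k$ of $G$ satisfy $G_1=0$. On the annulus,
\begin{equation}\label{eq:annulus}
  |\phi(z)-\beta z|\le\tfrac18\beta|z|
  \quad\text{and}\quad
  \|G(z)\|\le\tfrac18\beta|z|.
\end{equation}
In particular, $\phi(z)/(\beta z)$ has a holomorphic logarithm there. The mean values of $\log|\phi|$ over $|z|=r$ and $|z|=s$ thus differ by exactly $\log2$.

Let $J(t)$ be the mean value of $\log(1+\|G\|^2/|\phi|^2)$ over $|z|=t$. Since $\|\Phi\|^2=|\phi|^2+\|G\|^2$, the second inequality of Lemma~\ref{lem:means} becomes
\begin{equation}\label{eq:deficit}
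  J(s)-J(r)\geq2(1-\delta)\log2.
\end{equation}
By \eqref{eq:annulus}, we have $\|G\|^2/|\phi|^2\le1/49$ on the annulus. For $0\le x\le1/49$, we have $0.98x\le\log(1+x)\le x$. Using \eqref{eq:annulus} once more, together with Parseval's identity, we get
\begin{equation}\label{eq:J-bounds}
  \frac23\sum_{k}\|G_k\|^2t^{2k-2}\le\beta^2J(t)\le\frac43\sum_{k}\|G_k\|^2t^{2k-2}
  \quad\text{for }s\le t\le r.
\end{equation}
Put $\Sigma=\sum_{k\geq2}\|G_k\|^2r^{2k}$. Since $G_1=0$ and $s=r/2$, the estimates \eqref{eq:deficit} and \eqref{eq:J-bounds} give
\[
  2\log2\,(1-\delta)\beta^2r^2
  \le\frac43\Bigl(4\|G_0\|^2+\frac\Sigma4\Bigr)-\frac23\bigl(\|G_0\|^2+\Sigma\bigr)
  =\frac{14\|G_0\|^2-\Sigma}{3}.
\]
This has two consequences:
\[
  \Sigma\le14\|G_0\|^2
  \quad\text{and}\quad
  \|G_0\|\geq\tfrac12\beta r\sqrt{1-\delta}.
\]
By the first of these and the Cauchy--Schwarz inequality,
\[
  \max_{|z|\le s}\|G(z)\|\le\|G_0\|+(\Sigma/12)^{1/2}\le3\|G_0\|.
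\]
The vector $\ell_Q(G)$ is an orthogonal projection of $\ell_Q(\Phi)$. Applying \eqref{eq:near-evaluation} to $G$, we conclude that
\[
  \|\ell_Q(\Phi)\|\geq\|\ell_Q(G)\|\geq\tfrac12\|G_0\|\geq\tfrac14\beta r\sqrt{1-\delta}.
\]
Since $\beta\geq89r$, this proves \eqref{eq:round-goal}.
\end{proof}

\section{Lattices with a short vector and completion of the proof}\label{sec:thin}

After a rotation, the short vector lies on the frequency axis. The argument then uses only the modulus of the window, and it needs a lower bound on only one half-line.

\begin{proposition}\label{prop:thin}
Let $P\colon\R\to\C$ be continuous, and assume that
\begin{equation}\label{eq:P}
  P(y)\neq0\quad\text{and}\quad|P(y+v)|\le5\,\e^{|v|}|P(y)|
  \quad\text{for all }y\le1\text{ and }v\in\R.
\end{equation}
Let $\Lambda=\Z(a,\sigma)+\Z(0,b)$, where $a>0$, $\sigma\in\R$, $0<b\le1/4$, and $ab<1$. Then $\cG(P\varphi,\Lambda)$ has a positive lower frame bound.
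\end{proposition}

We put $\tau=1/b\geq4$ and $h=\tau-a>0$. Fix $x\in\R$. For $i\in\Z$, let $j_i$ be the unique integer for which
\[
  y_i:=x+i\tau-j_ia\in(1-a,1],
\]
and put $u_i=1-y_i\in[0,a)$. Since $\tau>a$, the sequence $(j_i)$ is strictly increasing. The weight that we need is built from the function
\[
  \psi(u)=\frac{u(a-u)}{h}.
\]

\begin{lemma}\label{lem:weight}
For all $i,m\in\Z$,
\[
  \psi(u_i)-\psi(u_{i+m})-2my_i-m^2\tau\le-2|m|.
\]
\end{lemma}

\begin{proof}
Put $d_i=\psi(u_i)-\psi(u_{i+1})$. We first show that
\begin{equation}\label{eq:increments}
  -2u_{i+1}\le d_i\le\tau-2u_i.
\end{equation}
We use the identities $\psi(u)-\psi(u-h)=\tau-2u$ and $u_{i+1}=u_i-h+(j_{i+1}-j_i-1)a$.

If $j_{i+1}=j_i+1$, then $h\le u_i<a$ and $d_i=\tau-2u_i=a-h-2u_{i+1}$. So \eqref{eq:increments} holds in this case. Otherwise, $u_i-h<0$ and $a-u_{i+1}\le h$. The first inequality gives $\psi(u_i-h)<0\le\psi(u_{i+1})$, and hence $d_i\le\tau-2u_i$. The second gives $d_i\geq-\psi(u_{i+1})\geq-u_{i+1}$. This proves \eqref{eq:increments}. In particular, $-2\tau\le d_i\le\tau$ for all $i$.

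The case $m=0$ of the lemma is trivial. For $m\geq1$, we have $\psi(u_i)-\psi(u_{i+m})\le m\tau-2u_i$. The left side in the lemma is then at most
\[
  -2m+(m-1)(2u_i-m\tau)\le-2m.
\]
For $m=-n$ with $n\geq1$, we have $\psi(u_i)-\psi(u_{i-n})\le2u_i+2(n-1)\tau$. The left side is then at most
\[
  2n-(n^2-2n+2)\tau\le2n-n\tau\le-2n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Write $g=P\varphi$. For $f\in L^2(\R)$, periodization and Parseval's identity on $[0,\tau]$ give
\begin{equation}\label{eq:ron-shen}
  \sum_{j,m\in\Z}|\langle f,M_{j\sigma+mb}T_{ja}g\rangle|^2
  =\tau\int_0^\tau\sum_{j\in\Z}\Bigl|\sum_{k\in\Z}R_{j,k}(x)f(x+k\tau)\Bigr|^2dx,
\end{equation}
where
\[
  R_{j,k}(x)=\e^{-2\pi\ii j\sigma(x+k\tau)}\,\overline{g(x+k\tau-ja)}.
\]
It suffices to bound the matrix $R(x)$ from below on $\ell^2(\Z)$, uniformly in $x$.

We keep only the rows $j_i$ and write the matrix $(R_{j_i,k}(x))_{i,k\in\Z}$ as $D(I+L)$, where $D$ is its diagonal part. Then
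\[
  |D_{i,i}|=|g(y_i)|\geq\gamma:=\min_{1-a\le y\le1}|g(y)|>0.
\]
The matrix $L$ has zero diagonal. By \eqref{eq:P}, for $m\neq0$,
\[
  |L_{i,i+m}|=\frac{|g(y_i+m\tau)|}{|g(y_i)|}\le5\exp\bigl(|m|\tau-\pi\tau(2my_i+m^2\tau)\bigr).
\]
Let $\Omega$ be the diagonal matrix with entries $\e^{\pi\tau\psi(u_i)}$. These entries lie between $1$ and $\e^{\pi\tau a^2/(4h)}$. Lemma~\ref{lem:weight} gives
\[
  |(\Omega L\Omega^{-1})_{i,i+m}|\le5\,\e^{-(2\pi-1)|m|\tau}\le5\,\e^{-20|m|}.
\]
Summing over $m\neq0$, we get $\|\Omega L\Omega^{-1}\|\le1/2$. Therefore,
\[
  \|R(x)c\|_{\ell^2}\geq\|D(I+L)c\|_{\ell^2}\geq\frac\gamma2\,\e^{-\pi\tau a^2/(4h)}\,\|c\|_{\ell^2}
  \quad\text{for all }c\in\ell^2(\Z).
\]
The constant does not depend on $x$, so \eqref{eq:ron-shen} gives the lower frame bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eps>0$ satisfying \eqref{eq:eps-one} and \eqref{eq:eps-two}. Every ray in the hypothesis contains the origin. So $Q$ is $\eps$-flat at $0$, and we may assume that $Q(0)=1$. The windows $Q\varphi$ and $Q_\theta\varphi$ are Schwartz functions, so only the lower frame bound is in question. Let $\vol(\Lambda)<1$, and let $b$ be the length of a shortest nonzero vector of $\Lambda$.

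If $b>1/4$, then Proposition~\ref{prop:round} applies.

If $b\le1/4$, choose $\theta$ such that $\e^{-\ii\theta}\Lambda$ contains $(0,b)$. This vector is primitive, so $\e^{-\ii\theta}\Lambda$ has the form required in Proposition~\ref{prop:thin}. Replacing $\theta$ by $\theta+\pi$ does not change the rotated lattice. We may therefore assume that $Q$ is $\eps$-flat on $\e^{\ii\theta}(-\infty,0]$. By Lemma~\ref{lem:flat}(ii), the function $P=Q_\theta$ satisfies \eqref{eq:P}. Hence $\cG(Q_\theta\varphi,\e^{-\ii\theta}\Lambda)$ is a frame. By Lemma~\ref{lem:rotation}, so is $\cG(Q\varphi,\Lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We prove (i). Put $R=n/\eps$. Suppose that two opposite rays contain points $z_+$ and $z_-$ with $|z_+-w_j|<R$ and $|z_--w_k|<R$. Some convex combination of $z_+$ and $z_-$ equals $0$. The same combination of $w_j$ and $w_k$ then has modulus less than $R$, contrary to the assumption. So one of the two rays stays at distance at least $R$ from all the zeros. For $z$ on that ray,
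\[
  |Q(z+w)|\le(1+|w|/R)^n|Q(z)|\le\e^{\eps|w|}|Q(z)|,
\]
and Theorem~\ref{thm:main} applies.

Part (ii) follows from (i), because the zeros of $Q(\cdot-c)$ lie in a disc of fixed radius around $c$.

For (iii), note that dilations preserve universality, since they act on lattices by matrices of determinant one. The window is a dilate of $Q(t/\alpha)\varphi(t)$ with $\alpha=\sqrt{\gamma/\pi}$. By assumption, no segment $[w_j,w_k]$ contains $0$. The segments $[\alpha w_j,\alpha w_k]$ therefore satisfy the hypothesis of (i) for large $\gamma$.

For (iv), let $Q(z)=1+\int_{[0,\eps]}\e^{\zeta sz}\,d\mu(s)$. If $\re(\zeta z)\le0$, then $|Q(z)|\geq\frac23$ and $|Q(z+w)|\le\frac43\,\e^{\eps|w|}$. So $Q$ is $\eps$-flat on this closed half-plane, which contains one of any two opposite rays.
\end{proof}

\section{Zeros on both sides of the origin}\label{sec:converse}

We construct a bounded sequence in the kernel of the Ron--Shen matrix. In all but two rows of each period, two dominant terms cancel each other. In the remaining two rows, the only dominant term is placed near a zero of $Q$.

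\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $g=Q\varphi$, and let $\alpha<0<\beta$ be the extreme real zeros of $Q$. Fix $0<\eta<\frac12\min\{|\alpha|,\beta\}$ so small that $Q$ has opposite signs at $\alpha\pm\eta$, and also at $\beta\pm\eta$. We use the $q$ parameters
\begin{equation}\label{eq:box}
  u\in[\alpha-\eta,\alpha+\eta],\qquad v\in[\beta-\eta,\beta+\eta],\qquad s_1,\ldots,s_{q-2}\in[\tfrac12,2].
\end{equation}
Set
\[
  d=v-u,\qquad\tau=qd,\qquad a=(q-1)d,\qquad b=1/\tau,\qquad y_j=v+jd.
\]
Then $ab=(q-1)/q$ and $0<v=y_0<\cdots<y_{q-1}=u+\tau<\tau$. All estimates below are for $q\to\infty$ and are uniform on the box \eqref{eq:box}. Note that $\tau$ is comparable to $q$.

Since $d>2\eta$, we have $y_j>\beta+\eta$ and $y_j-\tau<\alpha-\eta$ for $1\le j\le q-2$. At these points, $|Q|$ is bounded below by a positive constant and above by a power of $q$. Define
\[
  r_j=-s_j\,\frac{g(y_j-\tau)}{g(y_j)}\quad(1\le j\le q-2),
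  \qquad
  r_0=|r_1\cdots r_{q-2}|^{-1},
\]
and extend $(r_j)$ to $\Z$ with period $q-1$. Let $c_0=1$ and $c_k=r_kc_{k-1}$ for $k\in\Z$. Then $c_{k+q-1}=\pm c_k$, with a sign independent of $k$. In particular, $c$ is bounded.

For $0\le j\le q-1$, put
\[
  E_j=\sum_{k\in\Z}g(v+k\tau-ja)\,c_k=\sum_{m\in\Z}g(y_j+m\tau)\,c_{j+m}.
\]
It suffices to find parameters for which $E_0=\cdots=E_{q-1}=0$. Indeed, since $qa=(q-1)\tau$, the first sum then vanishes for all $j\in\Z$. The nonzero measure $\sum_kc_k\delta_{v+k\tau}\in M^\infty(\R)$ then annihilates $\cG(g,a\Z\times b\Z)$, and Theorem~\ref{thm:injective} applies.

We first estimate the ratios. For $1\le j\le q-2$,
\begin{equation}\label{eq:ratios}
  \log|r_j|=\pi\tau(2y_j-\tau)+O(\log q).
\end{equation}
Since $y_j+y_{q-1-j}=u+v+\tau$, summation gives $\log r_0=-\pi\tau(q-2)(u+v)+O(q\log q)$. Because $u$ and $v$ have opposite signs, there is a constant $\kappa<1$ with $|u+v|\le\kappa d$ on the box. Therefore,
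\begin{equation}\label{eq:ratio-bounds}
  |\log r_0|\le\kappa\pi\tau^2+o(\tau^2),
  \qquad
  \bigl|\log|r_k|\bigr|\le\pi\tau^2+o(\tau^2)\quad\text{for all }k\in\Z.
\end{equation}

Next, let $p_{j,m}=\varphi(y_j+m\tau)|c_{j+m}|$. Then
\[
  \log\frac{p_{j,m+1}}{p_{j,m}}=-\pi\tau\bigl((2m+1)\tau+2y_j\bigr)+\log|r_{j+m+1}|.
\]
We claim that this is at most $-2\pi\tau^2+o(\tau^2)$ for $m\geq0$, and at least $2\pi\tau^2-o(\tau^2)$ for $m\le-2$. For $m\geq1$ and for $m\le-3$, the claim follows from \eqref{eq:ratio-bounds} and $0<y_j<\tau$. For $m=0$, it follows from \eqref{eq:ratios} if $j\le q-3$, and otherwise from \eqref{eq:ratio-bounds} and $y_j=\tau-O(1)$. For $m=-2$, it follows from \eqref{eq:ratios} if $j\geq2$, and otherwise from \eqref{eq:ratio-bounds} and $y_j=O(1)$. Since $Q$ grows polynomially, the claim gives
\begin{equation}\label{eq:two-terms}
  E_j=g(y_j)c_j+g(y_j-\tau)c_{j-1}+O\bigl(\e^{-\tau^2}(p_{j,0}+p_{j,-1})\bigr).
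\end{equation}

For $1\le j\le q-2$, the ratio $p_{j,0}/p_{j,-1}$ is bounded by a power of $q$. For the two remaining rows, the first estimate in \eqref{eq:ratio-bounds} shows that
\[
  \frac{p_{0,-1}}{p_{0,0}}=\frac{\e^{-\pi\tau(\tau-2v)}}{r_0}
  \quad\text{and}\quad
  \frac{p_{q-1,0}}{p_{q-1,-1}}=r_0\,\e^{-\pi\tau(\tau+2u)}
\]
are at most $\exp(-(1-\kappa)\pi\tau^2+o(\tau^2))$. Hence \eqref{eq:two-terms} yields, with $1\le j\le q-2$ in the middle formula,
\[
  \frac{E_0}{\varphi(v)c_0}=Q(v)+o(1),
  \qquad
  \frac{E_j}{g(y_j-\tau)c_{j-1}}=1-s_j+o(1),
  \qquad
  \frac{E_{q-1}}{\varphi(u)c_{q-2}}=Q(u)+o(1).
\]
These are $q$ real continuous functions on the box \eqref{eq:box}. For large $q$, each of them has opposite signs on the two faces belonging to its own variable $v$, $s_j$, or $u$. By the Poincar\'e--Miranda theorem, they have a common zero.
\end{proof}

\begin{thebibliography}{99}
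\footnotesize

\bibitem{BBG} A.~Baranov, Yu.~Belov, and K.~Gr\"ochenig, Complete interpolating sequences for the Gaussian shift-invariant space, \emph{Appl. Comput. Harmon. Anal.} 61 (2022), 191--201.

\bibitem{BKL} Yu.~Belov, A.~Kulikov, and Yu.~Lyubarskii, Gabor frames for rational functions, \emph{Invent. Math.} 231 (2023), 431--466.

\bibitem{BGL} A.~Borichev, K.~Gr\"ochenig, and Yu.~Lyubarskii, Frame constants of Gabor frames near the critical density, \emph{J. Math. Pures Appl.} 94 (2010), 170--182.

\bibitem{DGLST} J.~de Dios Pont, K.~Gr\"ochenig, L.~Liehr, I.~Shafkulovska, and M.~A. Taylor, Gabor frames of totally positive functions: a complete characterization, preprint, 2026.

\bibitem{Fau} M.~Faulhuber, On the parity under metaplectic operators and an extension of a result of Lyubarskii and Nes, \emph{Results Math.} 75 (2020), Paper No.~8.

\bibitem{FP} M.~Faulhuber and P.~Petersen, The frame set of the first Hermite function, arXiv:2609.02610, 2026.

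\bibitem{FK} H.~G. Feichtinger and N.~Kaiblinger, Varying the time-frequency lattice of Gabor frames, \emph{Trans. Amer. Math. Soc.} 356 (2004), 2001--2023.

\bibitem{GroBook} K.~Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, Boston, 2001.

\bibitem{Gro07} K.~Gr\"ochenig, Gabor frames without inequalities, \emph{Int. Math. Res. Not.} 2007, Art. ID rnm111.

\bibitem{Gro14} K.~Gr\"ochenig, The mystery of Gabor frames, \emph{J. Fourier Anal. Appl.} 20 (2014), 865--895.

\bibitem{GL} K.~Gr\"ochenig and Yu.~Lyubarskii, Gabor frames with Hermite functions, \emph{C. R. Math. Acad. Sci. Paris} 344 (2007), 157--162.

\bibitem{GRS} K.~Gr\"ochenig, J.~L. Romero, and J.~St\"ockler, Sampling theorems for shift-invariant spaces, Gabor frames, and totally positive functions, \emph{Invent. Math.} 211 (2018), 1119--1148.

\bibitem{GS} K.~Gr\"ochenig and J.~St\"ockler, Gabor frames and totally positive functions, \emph{Duke Math. J.} 162 (2013), 1003--1031.

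\bibitem{HLV} A.~Horst, J.~Lemvig, and A.~E. Videb{\ae}k, On the non-frame property of Gabor systems with Hermite generators and the frame set conjecture, \emph{Appl. Comput. Harmon. Anal.} 76 (2025).

\bibitem{JS} A.~J.~E.~M. Janssen and T.~Strohmer, Hyperbolic secants yield Gabor frames, \emph{Appl. Comput. Harmon. Anal.} 12 (2002), 259--267.

\bibitem{Lem17} J.~Lemvig, On some Hermite series identities and their applications to Gabor analysis, \emph{Monatsh. Math.} 182 (2017), 899--912.

\bibitem{Lem26} J.~Lemvig, On the Gabor frame set of polynomial--Gaussian windows, arXiv:2611.05337, 2026.

\bibitem{LST} L.~Liehr, I.~Shafkulovska, and M.~A. Taylor, Derivatives of theta functions and a problem of Lyubarskii and Nes, arXiv:2609.27846, 2026.

\bibitem{Lyu} Yu.~Lyubarskii, Frames in the Bargmann space of entire functions, in \emph{Entire and Subharmonic Functions}, Adv. Soviet Math. 11, Amer. Math. Soc., 1992, 167--180.

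\bibitem{LN} Yu.~Lyubarskii and P.~G. Nes, Gabor frames with rational density, \emph{Appl. Comput. Harmon. Anal.} 34 (2013), 488--494.

\bibitem{RS} A.~Ron and Z.~Shen, Weyl--Heisenberg frames and Riesz bases in $L_2(\R^d)$, \emph{Duke Math. J.} 89 (1997), 237--282.

\bibitem{Seip} K.~Seip, Density theorems for sampling and interpolation in the Bargmann--Fock space I, \emph{J. Reine Angew. Math.} 429 (1992), 91--106.

\bibitem{SW} K.~Seip and R.~Wallst\'en, Density theorems for sampling and interpolation in the Bargmann--Fock space II, \emph{J. Reine Angew. Math.} 429 (1992), 107--113.

\bibitem{UZ} A.~Ulanovskii and I.~Zlotnikov, Periodic non-uniqueness sets for shift-invariant spaces and parity-based obstructions to the frame property for Gabor systems, arXiv:2606.31450, 2026.

\end{thebibliography}

\end{document}
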